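\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{sit}[Theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Proj}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\DeclareMathOperator{\cg}{cov.gon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title[Covering gonality of hypersurfaces]{Covering gonality of hypersurfaces\\ in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14K12, 14H51, 14E08}
\keywords{Abelian variety, theta divisor, covering gonality, rigidity, Gauss map}

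\begin{abstract}
We prove that every smooth hypersurface in a simple abelian variety of dimension $g$ has covering gonality at least $g/2+1$. The linear order of growth is optimal. The proof rests on a rigidity theorem for curves of given gonality in abelian varieties.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $A$ be a complex abelian variety of dimension $g\ge 2$, and let $X\subseteq A$ be a reduced, irreducible, ample hypersurface, for instance an irreducible theta divisor. The \emph{covering gonality} $\cg(X)$ is the least integer $d$ such that a general point of $X$ lies on an irreducible curve whose normalization has a map of degree $d$ to $\Proj^1$. Since $A$ contains no rational curve, $\cg(X)\ge 2$.

We are concerned with the problem whether $\cg(X)$ has to grow with $g$, when neither $A$ nor $X$ is supposed to be general. There are two evident obstacles. The theta divisor of a hyperelliptic jacobian is covered by hyperelliptic curves, but it has a large singular locus. Also, $X$ is covered by its intersections with the translates of any abelian subvariety, which may have small dimension. We show that there is no other obstacle.

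\begin{Theorem}\label{main}
Let $X$ be a reduced, irreducible, ample hypersurface in an abelian variety $A$ of dimension $g\ge2$, and let $d=\cg(X)$. Then at least one of the following holds:

\noindent $(i)$ $\Sing(X)$ is non-empty, of codimension at most $2d-2$ in $X$;

\noindent $(ii)$ $A$ contains a non-zero abelian subvariety, possibly $A$ itself, of dimension at most $2d-2$.

\noindent In particular, if $A$ is simple and $X$ is smooth, then
$$\cg(X)\ge \frac g2+1\,.$$
\end{Theorem}

Thus a curve through a very general point of a smooth hypersurface in a simple abelian variety of dimension $g$ has at least the gonality of a general curve of genus $g$. Together with a simple construction, this determines the order of growth.

\begin{Corollary}\label{order}
For every $g\ge 2$, the least covering gonality of a smooth hypersurface in a simple abelian variety of dimension $g$ lies between $g/2+1$ and $4g$.
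\end{Corollary}

For a simple principally polarized abelian variety $(A,\Theta)$ with $d=\cg(\Theta)\le (g+1)/2$, the theorem gives the Andreotti--Mayer condition $\dim\Sing(\Theta)\ge g-2d+1$. We actually prove a more general statement, Theorem \ref{general}, which applies to complete intersections and has the following consequence.

\begin{Corollary}\label{smallcodim}
Let $X$ be a smooth, irreducible, proper subvariety of dimension $n$ in a simple abelian variety of dimension $g$. If $2n\ge g+2$ then $\cg(X)\ge (n+3)/2$.
\end{Corollary}

Earlier lower bounds are of two kinds (see the survey \cite{CM}). The first kind uses the separation of points by the canonical system. In this way Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite[Thm. A]{BDELU} treated all smooth hypersurfaces in projective space. For a smooth $X\in|kL|$ in an abelian variety, this method and its refinement in \cite{CCZ} give bounds which grow with $k$. They give no growth for a smooth theta divisor, whose canonical map has degree $g!$. The second kind, due to Pirola \cite{Pi}, Voisin \cite{Vo} and Martin \cite{Ma}, concerns all curves on a \emph{very general} abelian variety, and Martin's bound is linear in $g$. No such statement holds for every simple $A$, as $A$ may be a hyperelliptic jacobian. Finally, the inequality of Alzati and Pirola \cite{AP} needs no genericity, but it bounds the degree of irrationality and not the covering gonality. We know of no earlier bound tending to infinity with $g$ for arbitrary smooth theta divisors of simple abelian varieties.

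The argument has three parts. In \S\ref{s1} we use traces of holomorphic forms to control, to first order, the relative motion of the $d$ points in a divisor of a moving $g^1_d$. In \S\ref{s2} we deduce that, up to translation, these divisors depend on at most $d-1$ parameters, unless $A$ has a small abelian subvariety. This extends Pirola's rigidity theorem for hyperelliptic curves \cite{Pi}. For a family covering $X$, the remaining parameters must therefore be translations, and they produce $d$ translates of $X$ which meet non-transversally along a large subvariety. In \S\ref{s3} we bound the dimension of such a subvariety and conclude. Examples are given in \S\ref{s4}. We do not determine the best constant in Corollary \ref{order}.

\section{First part of the proof: traces of holomorphic forms}\label{s1}

We work over $\C$. We let $V=T_0A$, and we identify all tangent spaces of $A$ with $V$ by translation. The differential of a map $u$ is denoted by $u_*$.

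\begin{sit}\label{family}
By a \emph{family of $d$-gonal curves in $A$} we mean the following data: a smooth projective morphism $\cC\to T$ onto a smooth irreducible variety, whose fibers are connected curves; a finite morphism $f:\cC\to T\times\Proj^1$ over $T$, of degree $d$; and a morphism $u:\cC\to A$ which is non-constant on every fiber.

We choose a dense open subset $U\subseteq T\times\C\subseteq T\times\Proj^1$ over which $f$ is \'etale and $u$ is an immersion along the fibers of $\cC\to T$. Let $M\to U$ be the Galois closure of $f^{-1}(U)\to U$, with group $G$. There are $d$ liftings $\sigma_1,\dots,\sigma_d:M\to\cC$ of the map $M\to U$, and we put
$$u_i=u\circ\sigma_i:M\to A\,.$$
So $u_1(m),\dots,u_d(m)$ are the images in $A$ of the points of a fiber of $f$.
\end{sit}

The goal of this section is the following.

\begin{Proposition}\label{infinitesimal}
For a general point $m\in M$ there is a subspace $R\subseteq V$ of dimension at most $d-1$ which contains the images of all the linear maps $u_{i*}-u_{j*}:T_mM\to V$.
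\end{Proposition}

\begin{sit}\label{notation}
Since $M$ is \'etale over $T\times\C$, we have $T_mM=W\oplus\C\partial$, where $W$ is the tangent space to $T$ and $\partial$ is the coordinate vector field on $\C$. We let
$$v_i=u_{i*}(\partial)\in V,\qquad \varphi_i=u_{i*}|_W:W\to V\,.$$
By the choice of $U$, all the $v_i$ are non-zero.
\end{sit}

The first lemma is Mumford's trace argument \cite{Mu}. As in \cite{AP,Vo}, we apply it to forms of all degrees.

\begin{Lemma}\label{trace}
For every $p\ge0$ and all $w_1,\dots,w_p\in W$ one has
\begin{equation}\label{rel}
\sum_{i=1}^d v_i\wedge\varphi_i(w_1)\wedge\dots\wedge\varphi_i(w_p)=0\quad\text{in }\ {\textstyle\bigwedge^{p+1}}V\,.
\end{equation}
\end{Lemma}

\begin{proof}
We regard $\omega\in\bigwedge^{p+1}V^\vee$ as a holomorphic form on $A$. As $f$ is a finite morphism of smooth varieties, the trace of $u^*\omega$ is a holomorphic form on $T\times\Proj^1$ (see \cite{Gr}). Since $\Proj^1$ has no non-zero holomorphic $1$-form, this trace is pulled back from $T$. Its pull-back to $M$ is $\sum_i u_i^*\omega$, which is therefore killed by contraction with $\partial$. So the left hand side of (\ref{rel}) is annihilated by every $\omega$.
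\end{proof}

The second lemma is a version of a theorem of Bastianelli and Picoco on linear spaces in special position \cite[Thm. 2.5]{BP}, which improves on \cite{Ba}. We give a direct proof of the form we need.

\begin{Lemma}\label{span}
Let $E$ be a vector space and $I$ be a non-empty finite set. For $i\in I$, let $\xi_i\in\bigwedge^pE$, $p\ge1$, be a non-zero decomposable vector, and let $\Gamma_i\subseteq E$ be the corresponding $p$-dimensional subspace. Suppose that $\sum_{i\in I}\xi_i=0$ and that no proper non-empty subsum vanishes. Then
$$\dim\sum_{i\in I}\Gamma_i\le p+|I|-2\,.$$
\end{Lemma}

\begin{proof}
We use induction on $|I|\ge2$, for all $p$ at once. For $J\subseteq I$ we write $\xi_J=\sum_{i\in J}\xi_i$. Fix $i_0\in I$, and let $\Gamma=\Gamma_{i_0}$ and $I'=\{i\in I:\Gamma_i\ne\Gamma\}$. If $I'$ is empty the assertion is clear, so we assume it is not.

For each $J$, the vectors $x\in\Gamma$ with $x\wedge\xi_J=0$ form a subspace, which is proper unless $\xi_J\in\C\xi_{i_0}$. Hence we can choose $x\in\Gamma$ so that
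\begin{equation}\label{generic}
x\wedge\xi_J=0\ \Longrightarrow\ \xi_J\in\C\xi_{i_0}\qquad\text{for all }J\subseteq I\,.
\end{equation}
The vectors $x\wedge\xi_i$, $i\in I'$, are then non-zero and decomposable, and their sum is zero. We split $I'$ into minimal non-empty subsets $J_1,\dots,J_q$ on which this sum vanishes. By induction, the space $S_a=\C x+\sum_{i\in J_a}\Gamma_i$ has dimension at most $p+|J_a|-1$.

By (\ref{generic}), $\xi_{J_a}$ is a multiple of $\xi_{i_0}$. It is non-zero, because $J_a$ is a proper subset of $I$, and it lies in $\bigwedge^pS_a$. Thus $\Gamma\subseteq S_a$ for every $a$, and
$$\dim\sum_{i\in I}\Gamma_i\le p+\sum_{a=1}^q(|J_a|-1)\le p+|I'|-1\le p+|I|-2\,.$$
\end{proof}

We apply Lemma \ref{span} to the tangent spaces of the image of $\cC$ in $T\times A$, rather than in $A$. This takes all the relations (\ref{rel}) into account simultaneously.

\begin{proof}[Proof of Proposition \ref{infinitesimal}]
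Let $w_1,\dots,w_k$ be a basis of $W$, and consider the non-zero decomposable vectors
$$\xi_i=v_i\wedge\bigl(w_1+\varphi_i(w_1)\bigr)\wedge\dots\wedge\bigl(w_k+\varphi_i(w_k)\bigr)\in{\textstyle\bigwedge^{k+1}}(W\oplus V)\,.$$
A change of basis multiplies them by a common scalar. The corresponding subspaces are
$$\Gamma_i=\{w+\varphi_i(w)+\lambda v_i\ :\ w\in W,\ \lambda\in\C\}\,.$$
When we expand $\sum_i\xi_i$, the coefficient of each exterior monomial in $w_1,\dots,w_k$ is, up to sign, one of the sums (\ref{rel}). Hence $\sum_i\xi_i=0$.

Call $I\subseteq\{1,\dots,d\}$ \emph{null} if $\sum_{i\in I}\xi_i$ vanishes at every point of $M$. At a general point $m$, no other subsum vanishes. We fix a partition of $\{1,\dots,d\}$ into minimal non-empty null sets. For a member $I$ of this partition, the space $S_I=\sum_{i\in I}\Gamma_i$ has dimension at most $k+|I|-1$ by Lemma \ref{span}, and it projects onto $W$. Therefore $R_I=S_I\cap V$ has dimension at most $|I|-1$. For $i,j\in I$ it contains $v_i$, $v_j$ and $(\varphi_i-\varphi_j)(W)$, so that
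\begin{equation}\label{block}
\operatorname{im}(u_{i*}-u_{j*})\subseteq R_I\qquad(i,j\in I)\,.
\end{equation}

It remains to compare different members of the partition. Let $s_I=\sum_{i\in I}u_i$ and $s=\sum_{i=1}^du_i$. The coefficient of $w_1\wedge\dots\wedge w_k$ in $\sum_{i\in I}\xi_i$ shows that $\sum_{i\in I}v_i=0$ on $M$. So $s_I$ is constant on every connected component $N$ of a fiber of $M\to T$. The stabilizer $H\subseteq G$ of $N$ permutes $\sigma_1,\dots,\sigma_d$ transitively, because the fibers of $\cC\to T$ are irreducible. Summing the maps $s_I\circ h$ over $h\in H$, we find
$$|H|\,s_I=\frac{|H|\,|I|}{d}\,s\qquad\text{on }N\,.$$
Consequently the morphism $d\,s_I-|I|\,s:M\to A$ takes its values in the finite group of $|G|$-torsion points, and it is constant. For $i\in I$ we get
$$u_{i*}-\frac1d\,s_*=u_{i*}-\frac1{|I|}\,s_{I*}=\frac1{|I|}\sum_{j\in I}(u_{i*}-u_{j*})\,,$$
and by (\ref{block}) the image of this map lies in $R_I$. Thus $R=\sum_IR_I$ contains the images of all the differences $u_{i*}-u_{j*}$, and $\dim R\le\sum_I(|I|-1)\le d-1$.
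\end{proof}

\section{Second part of the proof: rigidity of $d$-gonal curves in abelian varieties}\label{s2}

We consider a family as in \ref{family}, and the morphism
$$\delta=(u_2-u_1,\dots,u_d-u_1):M\to A^{d-1}\,.$$
It records the divisors of the pencils up to translation in $A$. Here we prove the following rigidity result, in which $\dim T$ is arbitrary.

\begin{Proposition}\label{rigidity}
If $A$ contains no non-zero abelian subvariety of dimension at most $d-1$, then $\dim\delta(M)\le d-1$.
\end{Proposition}

\begin{remark}
For $d=2$ the sum $u_1+u_2$ is constant along each curve $C$ of the family, so $\delta$ maps $C$ onto a translate of the image of $u(C)$ under multiplication by $2$. The proposition then says that the curves move only by translation, which is Pirola's theorem \cite{Pi}. One may also compare Voisin's theorem \cite[Thm. 3.1]{Vo} that a rational equivalence class of effective $0$-cycles of degree $d$ on $A$ has dimension at most $d-1$. In Proposition \ref{rigidity} the rational equivalence class is allowed to vary.
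\end{remark}

Proposition \ref{infinitesimal} by itself only gives $\dim\delta(M)\le(d-1)^2$. To do better we project $A^{d-1}$ to $A$ by a general homomorphism. General projections of powers of abelian varieties were used for related purposes in \cite{Ma,CMNP}. The remark on matrices of maximal rank in the proof below is classical, see \cite{Fl}.

\begin{Lemma}\label{projection}
Let $M$ be a smooth irreducible variety, and let $\delta=(\delta_1,\dots,\delta_l):M\to A^l$ be a morphism. Suppose that, at a general point of $M$, the images of $\delta_{1*},\dots,\delta_{l*}$ span a subspace of $V$ of dimension at most $\rho$. If $A$ has no non-zero abelian subvariety of dimension at most $\rho$, then $\dim\delta(M)\le\rho$.
\end{Lemma}

\begin{proof}
Let $r$ be the largest rank of the maps $\sum_ic_i\delta_{i*}:T_mM\to V$, for $m\in M$ and $c\in\C^l$. Then $r\le\rho$. As $\Z^l$ is Zariski dense in $\C^l$, this rank is attained for some $c\in\Z^l$. Consider the morphism $\pi=\sum_ic_i\delta_i:M\to A$. After shrinking $M$, we may assume that $\pi$ is a smooth morphism onto a smooth locally closed subvariety $\Sigma\subseteq A$ of dimension $r$.

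We claim that, at every point of $M$,
\begin{equation}\label{flanders}
\delta_{i*}(\ker\pi_*)\subseteq\operatorname{im}\pi_*\qquad(i=1,\dots,l)\,.
\end{equation}
Suppose that $w\in\ker\pi_*$ and $\delta_{i*}(w)\notin\operatorname{im}\pi_*$. Take $w_1,\dots,w_r$ whose images form a basis of $\operatorname{im}\pi_*$. For small $\varepsilon\neq0$, the map $\pi_*+\varepsilon\delta_{i*}$ sends $w_1,\dots,w_r,w/\varepsilon$ to $r+1$ independent vectors. This contradicts the definition of $r$, and proves (\ref{flanders}).

Now let $F$ be a connected component of a fiber $\pi^{-1}(z)$. Along $F$, the image of $\pi_*$ is the \emph{fixed} subspace $T_z\Sigma\subseteq V$. By (\ref{flanders}), the differential of $\delta_i|_F$ takes its values in $T_z\Sigma$. The abelian subvariety $B$ generated by $\delta_i(F)-\delta_i(F)$ is, for large $\nu$, the closure of the image of the map
$$F^{2\nu}\to A,\qquad(x_1,y_1,\dots,x_\nu,y_\nu)\longmapsto\sum_{a=1}^\nu\bigl(\delta_i(x_a)-\delta_i(y_a)\bigr)\,.$$
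By generic smoothness, $T_0B\subseteq T_z\Sigma$. Thus $\dim B\le\rho$, and so $B=0$. This shows that $\delta$ contracts every component of every fiber of $\pi$. Hence $\dim\delta(M)\le r\le\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigidity}]
By Proposition \ref{infinitesimal}, Lemma \ref{projection} applies with $l=\rho=d-1$.
\end{proof}

\section{Third part of the proof: tangencies of translates}\label{s3}

We now state the general form of our result.

\begin{sit}\label{subcanonical}
For a line bundle $L$ on $A$, let $\phi_L:A\to\Pic^0(A)$ be the homomorphism $a\mapsto\tau_a^*L\otimes L^{-1}$, where $\tau_a$ is the translation by $a$. One calls $L$ \emph{non-degenerate} if $\phi_L$ is an isogeny. Ample line bundles are non-degenerate.

Let $X\subsetneq A$ be a reduced and irreducible local complete intersection of dimension $n\ge1$, with normal bundle $N_X$, so that $\omega_X=\det N_X$. We say that $X$ is \emph{subcanonical} if $\omega_X$ is ample and
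$$\omega_X^{\otimes k}\cong L|_X$$
for some $k\ge1$ and some non-degenerate line bundle $L$ on $A$. Reduced and irreducible ample hypersurfaces are subcanonical, and so are reduced and irreducible complete intersections of ample hypersurfaces.
\end{sit}

\begin{Theorem}\label{general}
Let $X\subsetneq A$ be a subcanonical subvariety of dimension $n$, and let $d=\cg(X)$. Then at least one of the following holds:

\noindent $(i)$ $\Sing(X)$ is non-empty and $\dim\Sing(X)\ge n-2d+2$;

\noindent $(ii)$ $A$ contains a non-zero abelian subvariety of dimension at most $g-n+2d-3$.
\end{Theorem}

Theorem \ref{main} is the case $n=g-1$.

\begin{sit}\label{gauss}
The top exterior power of the conormal map $N_X^\vee\to V^\vee\otimes\cO_X$, combined with an isomorphism $\bigwedge^{g-n}V^\vee\cong\bigwedge^nV$ given by a volume form, is a homomorphism
$$\gamma:\omega_X^{-1}\to{\textstyle\bigwedge^n}V\otimes\cO_X\,.$$
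It vanishes exactly on $\Sing(X)$. At a smooth point $x$, its image is the line $\bigwedge^nT_xX$.

We say that points $x_1,\dots,x_l\in X$ are \emph{tangentially dependent} if the map
$$\gamma(x_1)+\dots+\gamma(x_l):\ \bigoplus_{i=1}^l\omega_X^{-1}|_{x_i}\to{\textstyle\bigwedge^n}V$$
is not injective. This is a closed condition on $X^l$. A single point is tangentially dependent if and only if it is singular. For a hypersurface, the points $y+a_1,\dots,y+a_l$ are tangentially dependent when the translates $X-a_i$ fail to meet transversally at $y$. For theta divisors, such tangencies were studied by Ciliberto and van der Geer \cite[\S 11]{CG}.
\end{sit}

If two translates of a smooth hypersurface are tangent along a subvariety, then their normal bundles are isomorphic on it. The next proposition extends this familiar observation to several translates, at the cost of one dimension for each additional translate.

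\begin{Proposition}\label{tangency}
Let $X$ be subcanonical, let $a_1,\dots,a_d\in A$, and let $Y\subseteq A$ be an irreducible closed subvariety. Suppose that, for all $y\in Y$, the points $y+a_1,\dots,y+a_d$ lie on $X$ and are tangentially dependent. Then at least one of the following holds:

\noindent $(i)$ $\Sing(X)$ is non-empty and $\dim\Sing(X)\ge\dim Y-d+1$;

\noindent $(ii)$ for some $i\ne j$, a positive multiple of $a_i-a_j$ lies in an abelian subvariety $B\subseteq A$ with $\dim B\le g-\dim Y+d-2$.
\end{Proposition}

\begin{proof}
Consider the pairs $(J,Z)$, where $J\subseteq\{1,\dots,d\}$ is non-empty and $Z\subseteq Y$ is a non-empty irreducible closed subvariety, such that
$$\dim Z\ge\dim Y-d+|J|$$
and the points $y+a_i$, $i\in J$, are tangentially dependent for all $y\in Z$. The pair $(\{1,\dots,d\},Y)$ is one of them. We choose a pair with $|J|$ minimal. If $J=\{i\}$ then $Z+a_i\subseteq\Sing(X)$, which gives $(i)$. So we assume $|J|\ge2$.

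Let $D\subseteq Z$ be the closed set of those $y$ for which the points indexed by some proper non-empty subset $J'\subsetneq J$ are tangentially dependent. By minimality, a component $Z'$ of the locus corresponding to $J'$ satisfies
$$\dim Z'<\dim Y-d+|J'|\le\dim Z-1\,.$$
Thus $D$ is empty or has codimension at least $2$ in $Z$.

Let $\cL_i$ be the pull-back of $\omega_X$ by the map $Z\to X$, $y\mapsto y+a_i$. From $\gamma$ we get a homomorphism
$$\bigoplus_{i\in J}\cL_i^{-1}\to{\textstyle\bigwedge^n}V\otimes\cO_Z\,.$$
It has rank $|J|-1$ at every point of $Z\setminus D$, so its kernel there is a line subbundle. Moreover this kernel projects isomorphically onto each summand $\cL_i^{-1}$, since otherwise $J\setminus\{i\}$ would be dependent at some point outside $D$. Hence the $\cL_i$, $i\in J$, are mutually isomorphic on $Z\setminus D$. Because of the codimension of $D$, they become isomorphic on the whole normalization of $Z$, and then also on a desingularization $\tilde Z$.

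Fix two distinct indices $i,j\in J$, and let $k$ and $L$ be as in \ref{subcanonical}. We have
$$\bigl(\cL_i\otimes\cL_j^{-1}\bigr)^{\otimes k}\cong\bigl(\tau_{a_i}^*L\otimes\tau_{a_j}^*L^{-1}\bigr)|_Z\cong\phi_L(a_i-a_j)|_Z\,.$$
Therefore $a_i-a_j$ belongs to the kernel of the composition
$$A\stackrel{\phi_L}{\longrightarrow}\Pic^0(A)\longrightarrow\Pic^0(\tilde Z)\,.$$
The first map is an isogeny. The second one is dual to the homomorphism $\Alb(\tilde Z)\to A$, whose image contains a translate of $Z$. So the image of the composition has dimension at least $\dim Z$. The identity component $B$ of its kernel contains a positive multiple of $a_i-a_j$, and
$$\dim B\le g-\dim Z\le g-\dim Y+d-2\,.$$
This gives $(ii)$.
\end{proof}

To use part $(ii)$ we must know that the differences $a_i-a_j$ are not torsion points. The following reduction will ensure this.

\begin{Lemma}\label{stabilizer}
It suffices to prove Theorem \ref{general} when the stabilizer $K=\{a\in A:X+a=X\}$ is trivial.
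\end{Lemma}

\begin{proof}
The line bundle $\omega_X=\det N_X$ is $K$-equivariant, hence trivial on each orbit of $K$. Since it is ample, $K$ is finite. Let $q:A\to A'=A/K$ be the quotient map and $X'=q(X)$. Then $X=q^{-1}(X')$ is \'etale over $X'$. So $X'$ is a reduced and irreducible local complete intersection with trivial stabilizer, and $\omega_{X'}$ is ample because $q^*\omega_{X'}=\omega_X$.

Let $L'$ be the norm of $L$ with respect to $q$. Then $L'|_{X'}\cong\omega_{X'}^{\otimes k|K|}$. Moreover $q^*L'\cong\bigotimes_{a\in K}\tau_a^*L$ is algebraically equivalent to $L^{\otimes|K|}$, so $L'$ is non-degenerate. Thus $X'$ is subcanonical.

The gonality of a curve does not increase under a non-constant map, whence $\cg(X')\le\cg(X)$. Finally, $q$ preserves the dimension of the singular locus and the dimensions of abelian subvarieties. So the assertion for $X'$ implies that for $X$.
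\end{proof}

We can now put the three parts together.

\begin{proof}[Proof of Theorem \ref{general}]
We assume that the stabilizer of $X$ is trivial and that $(ii)$ fails, and we prove $(i)$. Since $d-1\le g-n+2d-3$, the hypothesis of Proposition \ref{rigidity} is satisfied.

There is a family of $d$-gonal curves as in \ref{family} such that $\dim T=n-1$, the map $u:\cC\to X$ is dominant, and $u$ maps a general fiber birationally onto its image. Indeed, one takes a covering family computing $\cg(X)$ (see \cite[\S 1]{BDELU}), makes a generically finite base change over which a pencil of degree $d$ is defined, and shrinks the base. Then $\dim M=n$, and each $u_i:M\to X$ is dominant. Let $M_0\subseteq M$ be a dense open subset on which all the $u_i$ are \'etale maps to the smooth locus of $X$.

For $i\ne j$ the map $u_i-u_j$ is not constant. Indeed, a constant value would stabilize $X$, so it would be $0$. But $u_i\ne u_j$, since $u$ is birational on a general fiber. As $A$ has only countably many torsion points, we can choose $m\in M_0$ such that none of the points $u_i(m)-u_j(m)$, $i\ne j$, is torsion. We put
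$$a_i=u_i(m)-u_1(m)\qquad(i=1,\dots,d)\,.$$

Let $F$ be an irreducible component of the fiber of $\delta|_{M_0}$ through $m$, and let $Y$ be the closure of $u_1(F)$. By Proposition \ref{rigidity},
\begin{equation}\label{dimY}
\dim Y=\dim F\ge n-d+1\,.
\end{equation}
On $F$ we have $u_i=u_1+a_i$, so $Y+a_i\subseteq X$ for all $i$.

At a point of $M_0$, we apply (\ref{rel}) to a basis $w_1,\dots,w_{n-1}$ of $W$. The $i$-th term is a generator of the top exterior power of the tangent space to $X$ at the value of $u_i$. Hence the values of $u_1,\dots,u_d$ are tangentially dependent. This being a closed condition, the points $y+a_1,\dots,y+a_d$ are tangentially dependent for all $y\in Y$, and Proposition \ref{tangency} applies.

In case $(ii)$ of that proposition, $B$ would be non-zero, because $a_i-a_j$ is not torsion. By (\ref{dimY}) it would have dimension at most $g-n+2d-3$, which we have excluded. So we are in case $(i)$: the singular locus of $X$ is non-empty, and
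$$\dim\Sing(X)\ge\dim Y-d+1\ge n-2d+2\,.$$
This proves Theorem \ref{general}, and with it Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smallcodim}]
We use two known facts on a smooth irreducible $n$-dimensional subvariety $X$ of a simple abelian variety $A$ of dimension $g$. Its normal bundle is ample \cite[Prop. 4.1]{Ha}, and $\pi_i(A,X)=0$ for $i\le2n-g+1$ by Sommese's Barth--Lefschetz theorem \cite{So}.

If $2n\ge g+2$, the restriction maps $H^i(A,\Z)\to H^i(X,\Z)$ are therefore isomorphisms for $i\le2$. By Hodge theory and the exponential sequence, $\Pic(A)\cong\Pic(X)$. Thus $\omega_X\cong L|_X$ for a line bundle $L$ on $A$. As $\omega_X$ is ample, $L\notin\Pic^0(A)$, that is $\phi_L\ne0$. Since $A$ is simple, $\phi_L$ is an isogeny, and $X$ is subcanonical. Now $(i)$ of Theorem \ref{general} is impossible, and $(ii)$ reads $g\le g-n+2d-3$. Hence $d\ge(n+3)/2$.
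\end{proof}

\section{On the sharpness of the bounds}\label{s4}

We show here that both alternatives in Theorem \ref{main} are needed, and that the bound in $(ii)$ has the correct order of magnitude.

\begin{sit}\label{example}
For every $h\ge2$ there is a hyperelliptic curve $C$ of genus $h$ whose jacobian $(J,\Theta)$ is simple. By \cite{Za} one may take $y^2=P(x)$, where $P\in{\mathbb Q}[x]$ has degree $2h+1$ and its Galois group is the full symmetric group. Let $B$ be any abelian variety, possibly zero, with a very ample line bundle $L_B$. On $A=J\times B$, the line bundle $\cO_J(2\Theta)\boxtimes L_B$ is ample and globally generated. So a general divisor $X$ in its linear system is smooth and irreducible.
\end{sit}

\begin{Proposition}\label{upper}
For $X$ as in \ref{example} one has $\cg(X)\le4h$.
\end{Proposition}

\begin{proof}
Let $x\in X$. Choose points $p_0,q_0\in C$ with $h^0(\cO_C(p_0+q_0))=1$, and consider the map
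$$\alpha:C\times C\to A,\qquad(p,q)\longmapsto x+\bigl([p+q-p_0-q_0],0\bigr)\,.$$
The fiber $\alpha^{-1}(x)$ is finite and contains $(p_0,q_0)$. If the image of $\alpha$ lies in $X$, then a translate of $C$ in $X$ passes through $x$.

Otherwise $\alpha^*X$ is an effective divisor through $(p_0,q_0)$. It has degree $2\Theta\cdot C=2h$ on the fibers of both projections. An irreducible component $E$ through $(p_0,q_0)$ maps onto one of the factors with degree at most $2h$, so its gonality is at most $4h$. Then $\alpha(E)$ is a curve in $X$ through $x$, of gonality at most $4h$.
\end{proof}

Taking $B=0$ we obtain the upper bound in Corollary \ref{order}, and the lower bound is Theorem \ref{main}. Taking for $B$ a power of $J$, we obtain smooth ample hypersurfaces of arbitrarily large dimension with
$$\frac h2+1\le\cg(X)\le4h\,.$$
Thus for a non-simple $A$, the least dimension of a simple factor cannot be replaced by $\dim A$ in the lower bound. Notice also that in all these examples $A$ itself is covered by hyperelliptic curves.

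\begin{sit}
For a singular hypersurface $X$ in a simple abelian variety, Theorem \ref{main} gives
$$\cg(X)\ge\frac c2+1\,,$$
where $c$ is the codimension of $\Sing(X)$ in $X$. Let $C$ be a curve of genus $g\ge4$ with simple jacobian. Its theta divisor is covered by translates of $C$. One has $c=2$ if $C$ is hyperelliptic and $c=3$ otherwise (see \cite[Ch. VI]{ACGH}). So the bound, rounded up to an integer, is attained by hyperelliptic and by trigonal curves with simple jacobian.
\end{sit}

\begin{remark}
If $C$ has gonality $n+1$, then the Abel--Jacobi map embeds its $n$-fold symmetric product in the jacobian as a smooth subvariety of covering gonality at most $n+1$. This suggests asking whether $\cg(X)\ge\dim X+1$ for every smooth proper subvariety $X$ of positive dimension in a simple abelian variety. Our argument does not give this: it loses about $d$ dimensions in Proposition \ref{rigidity} and as many again in Proposition \ref{tangency}, and it requires $X$ to be subcanonical.
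\end{remark}

\end{document}
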